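# The $L_p$ distortion of a finite metric is NP-hard to approximate within any constant, for every finite $p\neq 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_p(X)$ be the least distortion with which a finite metric space $X$ embeds into $L_p$. We prove that for every $p\in[1,\infty)\setminus\{2\}$ it is NP-hard to approximate $c_p(X)$ within any constant factor. For every $r\in[1,2)$ and every $D$, it is even NP-hard to distinguish metrics that embed isometrically into $L_r$ from metrics that do not embed into $L_1$ with distortion $D$. The reductions are deterministic and many-one, and they do not use Unique Games.

## 1. Introduction

For a finite metric space $X$, let $c_p(X)$ be the infimum of the distortions of embeddings of $X$ into $L_p$. One may equivalently embed into $\ell_p^n$ with $n$ unrestricted [Ba]. Linial's ICM survey lists finding nearly optimal embeddings as a major problem of the area [Li, Problem 1]. It also asks whether the $\ell_1$ metrics can be approximated by a computationally tractable cone [Li, §5].

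### Previous results

Always $c_\infty(X)=1$, and $c_2(X)$ can be computed by semidefinite programming [LLR]. For $n$-point spaces, Bourgain's theorem [Bo] gives an $O(\log n)$ approximation of every $c_p$. For $p\le2$ this improves to $O(\sqrt{\log n})$ by Chang, Naor and Ren [CNR], following [ALN].

Deciding whether $c_1(X)=1$ is NP-complete [Ka, AD]. Strong inapproximability is known when the target has fixed dimension [MS] or is a second input metric [KS].

Sparsest Cut, which is an optimization problem over the cone of $\ell_1$ metrics, is hard to approximate within every constant. This was first shown under the Unique Games Conjecture [CKKRS, KV], and a 2026 preprint of OpenAI proves NP-hardness [O1]. These results do not give a constant gap for $c_1$ through the standard reduction from optimization to membership, because that reduction needs inverse-polynomial accuracy.

I know of no earlier hardness result for approximating $c_p$ within a fixed factor greater than 1, for any $p$. Nor do I know of an earlier proof that isometric embeddability into $L_p$ is NP-hard for some $p>1$.

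### New results

**Theorem 1.** Fix $D\ge1$. The following promise problems are NP-hard under deterministic many-one reductions. The input is a finite metric space $X$ with polynomially bounded integer distances.

**(a)** For fixed $r\in[1,2)$, distinguish

- YES: $c_p(X)=1$ for all $p\in[1,r]$;
- NO: $c_p(X)>D$ for all $p\in[1,2]$.

**(b)** For fixed rational $p>2$, distinguish $c_p(X)=1$ from $c_p(X)>D$.

**(c)** For fixed real $p>2$ and $\varepsilon>0$ with $1+\varepsilon\le D$, distinguish $c_p(X)\le1+\varepsilon$ from $c_p(X)>D$.

**Corollary.** Suppose $\mathrm P\ne\mathrm{NP}$ and $p\in[1,\infty]$. Then $c_p$ has a polynomial-time constant-factor approximation if and only if $p\in\{2,\infty\}$.

Under the same assumption, part (a) shows that no class of metrics recognizable in polynomial time, convex or not, contains all $\ell_1$ metrics and has bounded $c_1$. It also shows that no polynomial-time algorithm embeds every $\ell_1$ metric into $\ell_1$ with bounded distortion.

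### Ideas and credit

The starting point is McNicholl's proof that the exponent of a Lebesgue space cannot be computed uniformly from a presentation [Mc]. Its key tool is the following identity, which underlies the embedding theorem of [BDK]. If $\theta,\theta_1,\theta_2,\dots$ are i.i.d. symmetric $t$-stable variables and $1\le s<t\le2$, then $\|\theta\|_s<\infty$ and
$$\Big\|\sum_b a_b\theta_b\Big\|_s=\|\theta\|_s\Big(\sum_b|a_b|^t\Big)^{1/t}.\tag{1}$$

Part (a) is a finite, complexity-theoretic counterpart of his theorem, and it uses (1) twice. First, (1) shows that $c_p(X)$ is nondecreasing in $p\in[1,2]$, so one reduction handles a whole range of exponents. Second, testing an embedding in a direction with stable coefficients forces its gradient to concentrate on a few mutually consistent labels.

Three other ideas are borrowed.

- Placing an independent constraint on every small set of positions, and decoding labels from gradients, adapts OpenAI's reduction for Vertex Cover [O2].
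- The reduction must write down every distance without knowing a satisfying assignment. For this we use secret sharing as in [BGW], in the spirit of zero-knowledge PCPs [GOS] and of the locally simulatable proofs of [BG].
- We select a good scale by a monotone energy, as in quantitative differentiation; see, for example, [CKN].

## 2. Games with computable local distributions

A *projection game* consists of finite sets $U,W$, a distribution on edges $(u,w)\in U\times W$, alphabets $\Sigma,\Gamma$, and a map $\pi_{uw}:\Sigma\to\Gamma$ for each edge. Its value $\operatorname{val}$ is the maximum of $\Pr[\pi_{uw}(\sigma(u))=\beta(w)]$ over labelings $\sigma:U\to\Sigma$ and $\beta:W\to\Gamma$. Shared or private randomness does not increase the value.

A *$k$-local system* is a family of distributions $\mu_V$ on $\Sigma^V$, for $V\subseteq U$ with $|V|\le k$, such that:

- $\mu_{V'}$ is the marginal of $\mu_V$ whenever $V'\subseteq V$;
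- $\mu_V$-almost surely, $\pi_{uw}(\sigma(u))=\pi_{u'w}(\sigma(u'))$ whenever $u,u'\in V$ have the common neighbour $w$.

The system is *global* if all the $\mu_V$ are marginals of one distribution on $\Sigma^U$.

**Proposition 2.** For all $k$ and $\delta>0$ there are alphabets $\Sigma,\Gamma$, an integer $Q$, and a deterministic polynomial-time algorithm with the following property. Given a 3CNF formula, it either correctly declares the formula unsatisfiable, or outputs a projection game and a $k$-local system with probabilities in $Q^{-1}\mathbb Z$. If the formula is satisfiable, the system is global. Otherwise $\operatorname{val}\le\delta$.

We use three published results.

- **PCP theorem** [AS, ALMSS]. We may assume that each clause has three distinct variables and that, if the formula is unsatisfiable, every assignment violates at least a fraction $\varepsilon_0$ of the clauses. Here $\varepsilon_0>0$ is absolute.
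- **Parallel repetition** [Ra]. For $\varepsilon_1,\delta>0$ there is $n_0$, independent of the alphabets, such that the $n_0$-fold repetition of any projection game of value at most $1-\varepsilon_1$ has value at most $\delta$.
- **Bivariate testing** (a special case of [PS]). Consider a field-valued table on a product of two $n$-element subsets of the field, with $n\ge100j$. Suppose it is within relative distance $10^{-3}$ of a table whose rows have degree at most $j$, and also of a table whose columns have degree at most $j$. Then it is within $10^{-2}$ of a polynomial of degree at most $j$ in each variable.

*Proof.* Take $n_0$ for $\varepsilon_1=10^{-5}\varepsilon_0$ and $\delta$. Put $K=kn_0$ and fix a finite field $\mathbb F$ with $|\mathbb F^*|\ge1000K$. Let $\mathcal R_j\subset\mathbb F[S,T]$ consist of the polynomials of degree at most $j$ in each variable. A *line* is a row or column of the grid $\mathbb F^*\times\mathbb F^*$.

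Let a clause $c$ have variables $v_1,v_2,v_3$, where the value $b_i\in\{0,1\}$ makes the $i$th literal true. Its five *names* are $v_1,v_2,v_3,(c,1),(c,2)$. Associate with it the identity
$$\prod_{i=1}^3(P_{v_i}-b_i)=S\,P_{c,1}+T\,P_{c,2}.\tag{2}$$

*The base game.* Choose uniformly a clause $c$, a line $\lambda$, a point of $\lambda$, and a name of $c$. The left player receives $(c,\lambda)$ and answers five univariate polynomials of degree at most $3K$. An answer that violates (2) on $\lambda$ is read as the valid answer $(b_1,b_2,b_3,0,0)$. The right player receives the name and the point, and answers an element of $\mathbb F$. The projection evaluates the named polynomial at the point.

*Value.* Suppose some labeling is rejected with probability at most $\varepsilon_1$. For all but a fraction $\varepsilon_0/10$ of the clauses, the conditional rejection probability is at most $10^{-4}$. Fix such a clause.

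For each of the ten choices of name and direction, the rejection probability is at most $10^{-3}$. So the right player's table for each name is within $10^{-2}$ of a member of $\mathcal R_{3K}$. By the Schwartz–Zippel lemma this polynomial is unique, so it depends only on the name.

On more than half of the grid, all five polynomials agree with the left player's row answers, and hence satisfy (2). Both sides of (2) have total degree at most $18K$, so (2) holds identically. At the origin it gives $P_{v_i}(0,0)=b_i$ for some $i$.

Set $v$ to true exactly when $P_v$ exists and $P_v(0,0)=1$. This satisfies all the clauses considered. Thus an unsatisfiable formula gives value at most $1-\varepsilon_1$.

*Local distributions.* Let $C$ be a set of clauses and $a$ an assignment satisfying them. Let $\Pi(C,a)$ be the set of families, indexed by the names of clauses in $C$, such that
$$P_v\in\mathcal R_K,\qquad P_v(0,0)=a_v,\qquad P_{c,j}\in\mathcal R_{3K},$$
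and (2) holds for each $c\in C$.

For any choice of the $P_v$, the left side of (2) lies in $\mathcal R_{3K}$ and vanishes at the origin. So the solutions $(P_{c,1},P_{c,2})$ form a coset of a fixed linear space. It follows that the uniform distribution on $\Pi(C,a)$ projects to the uniform distribution on $\Pi(C',a)$ for $C'\subseteq C$.

Let $V$ be a set of at most $K$ left questions, and let $C$ be their clauses. If $C$ is unsatisfiable, declare the formula unsatisfiable. Otherwise choose $a$, draw a uniform element of $\Pi(C,a)$, and answer the questions by restricting it to their lines. This defines $\mu_V$.

We claim that $\mu_V$ does not depend on $a$. Let $Z\in\mathcal R_K$ be the product of the factors $1-S/s$ or $1-T/s$ that define the lines in $V$. Then $Z(0,0)=1$. Given another assignment $a'$ satisfying $C$, replace each $P_v$ by $P_v+(a'_v-a_v)Z$.

The left side of (2) changes by $ZG_c\in\mathcal R_{3K}$, where $G_c(0,0)=0$. Split the monomials by a fixed rule to write $G_c=SG_{c,1}+TG_{c,2}$. Then $ZG_{c,j}\in\mathcal R_{3K}$, and we add it to $P_{c,j}$. Since $G_c$ depends only on the $P_v$, this gives a bijection $\Pi(C,a)\to\Pi(C,a')$. It preserves all answers to $V$, which proves the claim.

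Hence the $\mu_V$ form a $K$-local system. Each is computed by enumerating a set of bounded size. If the formula is satisfiable, taking $C$ to be all the clauses shows that the system is global.

Finally, repeat the game $n_0$ times and label tuples of questions coordinatewise. Any $k$ repeated questions involve at most $K$ base questions. ∎

## 3. The reduction

A *scheme* consists of integers $1=d_0<d_1<\dots<d_L=N$, each dividing the next, and integers $2\le h_\ell\le d_\ell/2$ for $1\le\ell\le L$.

Let $\mathcal P_\ell$ be the partition of $[N]$ into $d_\ell$ equal intervals, called *blocks*. A *batch* of level $\ell$ is an $h_\ell$-element subset $H\subseteq\mathcal P_\ell$. A *slot* is a pair $(H,J)$ with $H$ a batch and $J\in H$. Let $\mathcal S$ be the set of all slots, and let $\mathcal S_i=\{(H,J)\in\mathcal S:i\in J\}$.

Fix $r\ge1$ and a game with a $k$-local system, where $k=3|\mathcal S|$. Let $E$ be the Euclidean space with coordinates $(i,a)$, where $i\in[N]$ and $a\in\Sigma^{\mathcal S_i}$. Write $|\cdot|$ for its norm. For $q\in U^{\mathcal S}$ and $z\in E$, define a function of labelings $\sigma$ by
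$$x_q(z)(\sigma)=N^{-1/2}\sum_{i=1}^N z\big(i,(\sigma\circ q)|_{\mathcal S_i}\big).$$
It is linear in $z$, is bounded by $|z|$, and depends on at most $|\mathcal S|$ labels. For a function of at most $k$ labels, $\|\cdot\|_r$ denotes its $L_r$ norm under the local system.

Let $E_m$ consist of the vectors with all coordinates in $m^{-1}\mathbb Z\cap[-m,m]$. Put
$$X=U^{\mathcal S}\times E_m,\qquad \rho_0\big((q,z),(q',z')\big)=\|x_q(z)-x_{q'}(z')\|_r .$$
Any three points involve at most $k$ labels, so $\rho_0$ is a pseudometric. If the system is global, $\rho_0$ is realized in $L_r$.

**Proposition 3 (soundness).** Suppose that $p=1\le r<2$, or that $p=r>2$. For each $D\ge1$ there are a scheme and $\delta>0$ such that, for all alphabets, there is $m$ with the following property. For any game over these alphabets with a $k$-local system, if $F:X\to L_p$ satisfies
$$\rho_0(x,x')\le\|F(x)-F(x')\|_p\le D\big(\rho_0(x,x')+1/m\big)\qquad(x,x'\in X),\tag{3}$$
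then $\operatorname{val}>\delta$.

*Proof of Theorem 1.* For (a), increase $r$ to a rational number below 2 and put $p=1$. By the monotonicity that follows from (1), it suffices to distinguish $c_r=1$ from $c_1>D$. For (b) and (c), put $r=p$.

Take the scheme and $\delta$ from Proposition 3, applied with $2D$. Then apply Proposition 2, and then choose $m$. If the formula is declared unsatisfiable, output a fixed expander metric with $c_p>D$ [LLR, Ma]. Otherwise construct $X$. Its size $n$ is polynomial.

Put $\eta=1/(2m)$ and $\rho=(\rho_0^r+\eta^r)^{1/r}$ on distinct pairs. This is a metric, bounded independently of the input. Let $\xi\le1/(4m)$ be a positive rational. On distinct pairs choose symmetric values
$$\hat\rho\in[\rho+\xi,\rho+2\xi]\cap\tfrac{\xi}{4}\mathbb Z .$$
Then $\hat\rho$ is a metric and $\rho_0\le\hat\rho\le\rho_0+1/m$. Output $4\hat\rho/\xi$. If the formula is unsatisfiable, Proposition 3 gives $c_p>D$.

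It remains to choose $\xi$ and to treat satisfiable formulas.

*Rational $r$.* Take $\xi=1/(Mn^2)$ for a large constant integer $M$. Then $\hat\rho$ is computable in polynomial time, and on distinct pairs
$$\hat\rho^{\,r}=\rho_0^r+\eta^r(1+n^{-2}-a_{xx'}),\qquad 0\le a_{xx'}\le n^{-2}.$$
Let $\Delta$ be the metric equal to 1 on all distinct pairs. Let $\Delta_{xx'}$ be the same, except that it vanishes on the pair $\{x,x'\}$. Summing over unordered pairs, we have
$$\hat\rho^{\,r}=\rho_0^r+\eta^r\Big[\sum a_{xx'}\Delta_{xx'}+\Big(1+n^{-2}-\sum a_{xx'}\Big)\Delta\Big].$$
All coefficients are nonnegative. The $r$th powers of $L_r$ pseudometrics form a convex cone. This cone contains $\Delta$ and each $\Delta_{xx'}$, and it contains $\rho_0^r$ if the formula is satisfiable. In that case $c_r(X,\hat\rho)=1$.

*Real $r=p>2$.* Take a constant $\xi\le\varepsilon\eta/2$, so that $\rho\le\hat\rho\le(1+\varepsilon)\rho$. If the formula is satisfiable, $\rho$ is an $L_p$ metric. The law of $x_q(z)-x_{q'}(z')$ belongs to a finite list independent of the input, so $\hat\rho$ can be read from a fixed table. ∎

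## 4. Soundness: common estimates

Sections 4–6 prove Proposition 3. We smooth $F$ in the variable $z$ and find a level at which the gradients of different blocks in a batch point to consistent labels. We then show that the gradient of a block barely changes when the questions of the other blocks in its batch are erased. This yields a strategy for the game.

### Setup

Assume (3). There are a finite set $\Omega$, a finite measure $\nu$ on it, and functions $f^\omega:X\to\mathbb R$ such that
$$\|F(x)-F(x')\|_p^p=\int|f^\omega(x)-f^\omega(x')|^p\,d\nu(\omega).$$
For $p=1$ we take the $f^\omega$ to be $\{0,1\}$-valued, by the cut decomposition [DL].

Let $[z]$ be a nearest point of $E_m$ to $z\in E$. Put $f_q(z)=f^\omega(q,[z])$, suppressing $\omega$. With $e(z)=|z-[z]|+1/m$, (3) gives
$$\begin{aligned}\|x_q(z)-x_{q'}(z')\|_r-e(z)-e(z')&\le\|f_q(z)-f_{q'}(z')\|_{L_p(\nu)}\\&\le D\big(\|x_q(z)-x_{q'}(z')\|_r+e(z)+e(z')\big).\end{aligned}\tag{4}$$

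By dominated convergence, all Gaussian moments of $e$ tend to 0 as $m\to\infty$. We write $o(1)$ for quantities that tend to 0 as $m\to\infty$, uniformly in the game, $q$ and $F$, when the scheme, alphabets and smoothing times are fixed. We choose $m$ last, large enough to absorb all such terms.

Write
$$\mathbb I\,\Phi=\int\mathbb E\,\Phi\,d\nu,\qquad\|\Phi\|_*=(\mathbb I|\Phi|^p)^{1/p},$$
where $\mathbb E$ averages over all random objects that have not been fixed. Let $\gamma_s$ be the $L_s$ norm of a standard normal variable. Put $\bar p=\max(p,2)$ and $\gamma=\gamma_{\bar p}$.

Suppose a random function $Z$ of $\sigma$ is, at each $\sigma$, a centered Gaussian of variance at most $s^2$. Since $p\le r\le\bar p$,
$$(\mathbb E\|Z\|_r^p)^{1/p}\le\gamma s.\tag{5}$$

Let $g$ be a standard Gaussian vector and $B$ an independent standard Brownian motion in $E$. For $0<\tau<1$ put $\mathsf P_\tau\phi(z)=\mathbb E\phi(z+\sqrt\tau g)$, and define
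$$M_q^\tau=\mathsf P_\tau f_q(B_{1-\tau}),\qquad Y_q^\tau=\nabla\mathsf P_\tau f_q(B_{1-\tau}).$$
For fixed $q,\omega$ and $\tau'<\tau$ we have $Y_q^\tau=\mathbb E[Y_q^{\tau'}\mid B_{1-\tau}]$. Gaussian integration by parts and Bessel's inequality give
$$\nabla\mathsf P_\tau\phi(z)=\tau^{-1/2}\mathbb E[\phi(z+\sqrt\tau g)g],\qquad|\nabla\mathsf P_\tau\phi|^{\bar p}\le\tau^{-\bar p/2}\,\mathsf P_\tau|\phi|^{\bar p}.\tag{6}$$

We also use the Maurey–Pisier inequality [Pi]. If $G,G'$ are independent centered Gaussian vectors with covariance $s\,\mathrm{Id}$, $s\le1$, and $\phi$ is smooth and Lipschitz, then
$$\mathbb E|\phi(G)-\phi(G')|^p\le(\tfrac\pi2\gamma_p)^p\,\mathbb E|\nabla\phi(G)|^p.\tag{7}$$

For $v\in E$ and a block $J$, let $v_J$ be the projection of $v$ onto the coordinates $(i,a)$ with $i\in J$. Fix $u_*\in U$. For $A\subseteq\mathcal P_\ell$, let $q^A$ be obtained from $q$ by writing $u_*$ in every slot $(H,J)$ with $J\in A$.

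**Lemma 4.** For every fixed $q\in U^{\mathcal S}$:

1. $\|\langle Y_q^\tau,v\rangle\|_*\le D\|x_q(v)\|_r+o(1)|v|$ for all $v\in E$.
2. $\|\sqrt{d_\ell}\,(Y_q^\tau)_J\|_*\le2D$ for $J\in\mathcal P_\ell$ and $0\le\ell\le L$.
3. $\|M_q^\tau-f_q(B_1)\|_*\le2\gamma D\sqrt\tau$.
4. $\|f_q(B_1)-f_{q^A}(B_1)\|_*\le2\gamma D\sqrt{h_\ell/d_\ell}$ for $A\subseteq\mathcal P_\ell$ with $|A|\le h_\ell$.

*Proof.* For item 1, let $|v|=1$. Put $\zeta=\langle g,v\rangle$, $z^+=B_{1-\tau}+\sqrt\tau g$ and $z^-=z^+-2\sqrt\tau\zeta v$. Reflecting $g$ in (6) gives
$$\langle Y_q^\tau,v\rangle=\frac1{2\sqrt\tau}\,\mathbb E_g\big[\zeta\,(f_q(z^+)-f_q(z^-))\big].$$
By (4), its $L_p(\nu)$ norm is at most
$$D\|x_q(v)\|_r+\frac{D}{2\sqrt\tau}\,\mathbb E_g\big[|\zeta|(e(z^+)+e(z^-))\big].$$
Both $z^\pm$ are standard Gaussian vectors. By Cauchy–Schwarz, the last term therefore has $L_p$ norm $o(1)$ with respect to $B$.

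For item 2, apply item 1 with $v=g_J$ and take the $L_p$ norm in $g$. By (5),
$$\gamma_p\|(Y_q^\tau)_J\|_*\le\gamma Dd_\ell^{-1/2}+o(1).$$
Now use $\gamma/\gamma_p\le\sqrt{\pi/2}<2$.

For item 3, Jensen's inequality bounds the left side by $\|f_q(z^+)-f_q(B_1)\|_*$. By (4) and (5) this is at most $\gamma D\sqrt{2\tau}+o(1)$.

For item 4, only the indices $i\in\bigcup A$ contribute to $x_q(B_1)-x_{q^A}(B_1)$. At each $\sigma$ this difference has variance at most $2h_\ell/d_\ell$. Apply (4) and (5). ∎

### Random questions

From now on $q$ is random. Independently for each batch $H$, draw $w_H$ from the marginal distribution on $W$. Then draw the questions $q(H,J)$, $J\in H$, independently from the conditional distribution on $U$ given $w_H$.

Fix a level $\ell$ and a time $\tau$, and write $d=d_\ell$ and $h=h_\ell$. Let $H$ be an independent uniform batch of level $\ell$.

For $J\in H$ and $b\in\Gamma$, let $v_{J,b}$ be the projection of $v$ onto the coordinates $(i,a)$ with
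$$i\in J,\qquad\pi_{q(H,J),w_H}\big(a(H,J)\big)=b.$$
Put $v_{H,b}=\sum_{J\in H}v_{J,b}$ and $v_H=\sum_b v_{H,b}$. The second property of a local system gives the following.

> **(C)** For almost every $\sigma$ there is one label $b(\sigma)\in\Gamma$ such that all coordinates read by $x_q(\cdot)(\sigma)$ at indices $i\in\bigcup H$ belong to the part $(H,b(\sigma))$.

For $J\in H$ define
$$y_J=\sqrt d\,(Y_q^\tau)_J,\qquad\tilde y_J=\sqrt d\,\big(Y^\tau_{q^{H\setminus\{J\}}}\big)_J .$$
Their parts are $y_{J,b}$ and $\tilde y_{J,b}$. When $J,J'$ occur under $\mathbb I$ or $\|\cdot\|_*$ without being fixed or summed over, they are a uniform ordered pair of distinct blocks of $H$. By Lemma 4(2), both $\|y_J\|_*$ and $\|\tilde y_J\|_*$ are at most $2D$.

**Lemma 5 (erasing).** We have
$$\mathbb I|y_J-\tilde y_J|^{\bar p}\le2d^{\bar p/2-1}\tau^{-\bar p/2}\big(2\gamma D\sqrt{h/d}\big)^p .$$
For fixed $p,D,h,\tau$, this bound tends to 0 as $d\to\infty$.

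*Proof.* Condition on $A=H\setminus\{J\}$ and put $V=Y_q^\tau-Y_{q^A}^\tau$. The block $J$ is uniform among at least $d/2$ blocks, and $V$ does not depend on it. Hence $\mathbb E_J|V_J|^{\bar p}\le(2/d)|V|^{\bar p}$.

Also $|f_q-f_{q^A}|^{\bar p}=|f_q-f_{q^A}|^p$, since the functions are Boolean when $p=1$. Apply (6) and Lemma 4(4). The resulting power of $d$ is $-1/2$ for $p=1$ and $-1$ for $p>2$. ∎

**Lemma 6 (decoding).** Put
$$\Psi=\min(|\tilde y_J|,|\tilde y_{J'}|)^p\sum_b\frac{|\tilde y_{J,b}|^2\,|\tilde y_{J',b}|^2}{|\tilde y_J|^2\,|\tilde y_{J'}|^2},$$
with $\Psi=0$ if either vector vanishes. Then $\mathbb I\,\Psi\le2(2D)^p\operatorname{val}$.

*Proof.* Fix $H,J,J'$ and the questions of all other batches. The erasure removes every question of $H$ except $u=q(H,J)$, and $w_H$ is not an entry of $q$. So $\tilde y_J$ depends only on $u$ and $\chi=(\omega,B_{1-\tau})$. Likewise, $\tilde y_{J'}$ depends only on $u'=q(H,J')$ and $\chi$.

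Let $\lambda$ be the product of $\nu$ and the law of $B_{1-\tau}$. The functions $\beta=|\tilde y_J|^p$ and $\beta'=|\tilde y_{J'}|^p$ are bounded by some $R$, by (6). For every $u,u'$, their $\lambda$-integrals are at most $(2D)^p$, by Lemma 4(2).

We use correlated sampling, as in [Ho]. Two players share independent samples $\chi_1,\chi_2,\dots$ from the normalization of $\lambda$, and independent uniform $s_1,s_2,\dots\in[0,R]$. The player holding $u$ stops at the first $j$ with $s_j<\beta(\chi_j)$. He draws a coordinate $(i,a)$ with probability $\tilde y_J(i,a)^2/|\tilde y_J|^2$ and answers $a(H,J)$. If he never stops, he answers arbitrarily. The player holding $u'$ does the same with $J'$.

Fix $(w_H,u,u')$ with $\int\Psi\,d\lambda>0$. The probability that the players stop together and that their answers have the same projection is
$$\frac{\int\Psi\,d\lambda}{\int\max(\beta,\beta')\,d\lambda}\ge\frac{\int\Psi\,d\lambda}{2(2D)^p}.$$
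In the game, a right player holding $w_H$ can sample $u'$, simulate the second player, and project the answer. So the average agreement probability is at most $\operatorname{val}$. Averaging over the fixed data proves the lemma. ∎

## 5. Soundness for $p=1\le r<2$

Here $\gamma=1$. Fix $t\in(r,2)$ and put $L=\lceil(80D)^2\rceil$. Recursively put
$$\tau_\ell=(24D)^{-2}/d_{\ell-1}.$$
Then choose $h_\ell$, and then $d_\ell$, as large as Step 4 requires. These requirements involve only $r,t,D$ and $\tau_\ell$.

Write $Y^\ell=Y_q^{\tau_\ell}$. Define the norms
$$\mathcal N_\ell(v)=d_\ell^{-1/2}\sum_{J\in\mathcal P_\ell}|v_J|,$$
which measure how evenly $v$ is spread over the blocks. By Cauchy–Schwarz, $|v|=\mathcal N_0(v)\ge\mathcal N_1(v)\ge\dots\ge\mathcal N_L(v)$.

### Step 1. The gradient is spread over the blocks of the preceding level

Let $\mathcal A_\ell$ be the event $1/4\le M_q^{\tau_\ell}\le3/4$. We claim that
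$$\mathbb I\,1_{\mathcal A_\ell}\le1,\qquad\mathbb I\big[\mathcal N_{\ell-1}(Y^\ell)1_{\mathcal A_\ell}\big]\ge\tfrac18 .\tag{8}$$
Since $f_q$ is Boolean, Lemma 4(3) gives $\mathbb I\,1_{\mathcal A_\ell}\le8D\sqrt{\tau_\ell}\le1$.

For the second bound, fix $J\in\mathcal P_{\ell-1}$. Obtain $B'$ from $B$ by resampling the coordinates of $J$. By (4) and $\|\cdot\|_r\ge\|\cdot\|_1$,
$$\mathbb I|f_q(B_1)-f_q(B'_1)|\ge\gamma_1\sqrt{2/d_{\ell-1}}-o(1)\ge d_{\ell-1}^{-1/2}.$$

Take a smooth function $\kappa$ that equals 0 below $1/4$, equals 1 above $3/4$, and satisfies $|\kappa'|\le3$. Put $\phi=\kappa\circ\mathsf P_{\tau_\ell}f_q$. Since $\kappa\circ f_q=f_q$, Lemma 4(3) gives
$$\mathbb I|\phi(B_{1-\tau_\ell})-\phi(B'_{1-\tau_\ell})|\ge d_{\ell-1}^{-1/2}-12D\sqrt{\tau_\ell}=\tfrac12d_{\ell-1}^{-1/2}.$$
By (7), applied in the coordinates of $J$, the left side is at most
$$3\sqrt{\pi/2}\;\mathbb I\big[|Y^\ell_J|1_{\mathcal A_\ell}\big]\le4\,\mathbb I\big[|Y^\ell_J|1_{\mathcal A_\ell}\big].$$
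Summing over $J$ proves (8).

### Step 2. At some level it is also spread over the much finer blocks

Let $\mathcal N\le|\cdot|$ be a norm and $Y$ an integrable random vector. With $\Delta=\mathbb E|Y|-|\mathbb EY|$, we have
$$\mathbb E\mathcal N(Y)-\mathcal N(\mathbb EY)\le\Delta+\sqrt{2\Delta\,\mathbb E|Y|}.\tag{9}$$
To see this, choose a unit vector $v$ with $\mathbb EY=|\mathbb EY|v$. Since
$$\big|Y-|Y|v\big|^2=2|Y|\big(|Y|-\langle Y,v\rangle\big),$$
Cauchy–Schwarz gives $\mathbb E\big|Y-|Y|v\big|\le\sqrt{2\Delta\,\mathbb E|Y|}$. Also $\mathcal N(v)\,\mathbb E|Y|\le\mathcal N(\mathbb EY)+\Delta$. These two bounds give (9).

The numbers $a_\ell=\mathbb I|Y^\ell|$ are nondecreasing by the martingale property, and are at most $2D$ by Lemma 4(2). Apply (9) to $Y^{\ell+1}$ conditionally on $(\omega,q,B_{1-\tau_\ell})$, and then use Cauchy–Schwarz:
$$\mathbb I\big[\mathcal N_\ell(Y^{\ell+1})-\mathcal N_\ell(Y^\ell)\big]\le(a_{\ell+1}-a_\ell)+\sqrt{4D(a_{\ell+1}-a_\ell)}.$$
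Regrouping terms,
$$\begin{aligned}\sum_{\ell=1}^L\mathbb I\big[\mathcal N_{\ell-1}(Y^\ell)-\mathcal N_\ell(Y^\ell)\big]&\le a_1+\sum_{\ell=1}^{L-1}\mathbb I\big[\mathcal N_\ell(Y^{\ell+1})-\mathcal N_\ell(Y^\ell)\big]\\&\le2D+D\sqrt{8L}\le5D\sqrt L .\end{aligned}$$

So some summand on the left is at most $1/16$. Fix that level $\ell$, put $\tau=\tau_\ell$, and use the notation of Section 4. The integrand of that summand is nonnegative, so (8) yields
$$\mathbb I\big[|y_J|1_{\mathcal A_\ell}\big]=\mathbb I\big[\mathcal N_\ell(Y^\ell)1_{\mathcal A_\ell}\big]\ge\tfrac1{16}.$$

By (6), $\mathbb E_J|y_J|^2=|Y^\ell|^2\le1/\tau$. Hence $\mathbb I[(1+|y_J|^2)1_{\mathcal A_\ell}]\le2/\tau$. Write $|y_J|=\min(1,|y_J|)\max(1,|y_J|)$ and apply Cauchy–Schwarz to obtain
$$\mathbb I\min(1,|y_J|^2)\ge\tau/512.\tag{10}$$
This bound does not depend on $h$ or $d$.

### Step 3. The stable test

Fix the questions and $H$. Let $\theta_b$, $b\in\Gamma$, be independent copies of a symmetric $t$-stable variable $\theta$. Consider the random direction
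$$v=\sum_b\theta_b\,g_{H,b}.$$
By (C), $x_q(v)(\sigma)$ is $\theta_{b(\sigma)}$ times an independent Gaussian of variance $h/d$. Since $r<t$,
$$\mathbb E\|x_q(v)\|_r\le\|\theta\|_r\sqrt{h/d}.$$
On the other hand, (1) and Jensen's inequality give, for every $Y\in E$,
$$\mathbb E_{\theta,g}|\langle Y,v\rangle|=\|\theta\|_1\,\mathbb E_g\Big(\sum_b|\langle Y_{H,b},g\rangle|^t\Big)^{1/t}\ge\|\theta\|_1\gamma_1\Big(\sum_b|Y_{H,b}|^t\Big)^{1/t}.$$

Average Lemma 4(1) over $v$, noting that $\mathbb E|v|$ is bounded independently of the game and of $m$. With $C=2\|\theta\|_r/\|\theta\|_1$, we get
$$\mathbb I\,T\le CD\sqrt h,\qquad\text{where }T=\Big(\sum_b\Big(\sum_{J\in H}|y_{J,b}|^2\Big)^{t/2}\Big)^{1/t}.\tag{11}$$

### Step 4. Different blocks use the same labels

Let $\psi(v)=v/\max(1,|v|)$. This is the projection onto the unit ball, so it is 1-Lipschitz. Put
$$\alpha_J(b)=\frac{|y_{J,b}|^2}{\max(1,|y_J|^2)},$$
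and define $\tilde\alpha_J$ in the same way from $\tilde y_J$. Set
$$R(b)=\sum_{J\in H}\alpha_J(b),\qquad Z=\sum_bR(b)\le h,\qquad K=\sum_{J\ne J'\in H}\langle\alpha_J,\alpha_{J'}\rangle .$$
Then $\sum_bR(b)^{t/2}\le T^t$ and $\sum_bR(b)^2\le Z+K$.

Every $s\ge0$ satisfies $s\le2s^{t/2}+s^2/2$, as one sees by treating $s\le2$ and $s>2$ separately. Summing this with $s=R(b)$ gives $Z-K\le4T^t$. Therefore
$$Z-K\le\min(h,4T^t)\le4h^{1-1/t}T.$$
Integrating, and using (10) and (11),
$$\frac{h\tau}{512}\le4CDh^{3/2-1/t}+h^2\,\mathbb I\langle\alpha_J,\alpha_{J'}\rangle .$$
Since $t<2$, we can choose $h=h_\ell$ so that $4CDh^{1/2-1/t}\le\tau/1024$. Then
$$\mathbb I\langle\alpha_J,\alpha_{J'}\rangle\ge\frac{\tau}{1024h}.$$

We now pass to the erased vectors. We have
$$\sum_b|\alpha_J(b)-\tilde\alpha_J(b)|\le|y_J-\tilde y_J|\big(|\psi(y_J)|+|\psi(\tilde y_J)|\big).$$
Also $|\psi(v)|^2\le|v|$, and all entries of $\alpha_J$ and $\tilde\alpha_J$ lie in $[0,1]$. So Cauchy–Schwarz gives
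$$\mathbb I\big|\langle\alpha_J,\alpha_{J'}\rangle-\langle\tilde\alpha_J,\tilde\alpha_{J'}\rangle\big|\le4\sqrt{2D}\,\big(\mathbb I|y_J-\tilde y_J|^2\big)^{1/2}.$$
By Lemma 5 we can choose $d=d_\ell$ so that this is at most $\tau/(2048h)$.

Finally, $\min(1,s^2)\min(1,s'^2)\le\min(s,s')$ for $s,s'\ge0$. Hence $\langle\tilde\alpha_J,\tilde\alpha_{J'}\rangle\le\Psi$, and Lemma 6 gives
$$4D\operatorname{val}\ge\frac{\tau_\ell}{2048\,h_\ell}.$$
Any positive $\delta<\min_\ell\tau_\ell/(8192Dh_\ell)$ proves Proposition 3 in this case. Neither the scheme nor $\delta$ depends on the alphabets. ∎

## 6. Soundness for $p=r>2$

Here $\gamma=\gamma_p$. Concentration on few labels now comes from the lower bound in (3), applied to sparse changes. We use Rosenthal's inequality [Ro]: independent nonnegative variables $Z_b$ satisfy
$$\mathbb E\Big(\sum_bZ_b\Big)^{p/2}\le C_p\Big[\Big(\sum_b\mathbb EZ_b\Big)^{p/2}+\sum_b\mathbb EZ_b^{p/2}\Big].\tag{12}$$

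Put $c=4^{-p}/(2C_p)$. Choose $\epsilon\in(0,1)$ and an integer $h\ge2$ with
$$\epsilon^{p/2-1}(2D)^p\le c,\qquad2^{p/2}h^{1-p/2}(2D)^p\le c/2.$$
Define $c'>0$ by $2^{p/2}h^2(2c')^p=c/2$. Put $L=\lceil(16D)^p/\epsilon\rceil$, $h_\ell=h$, and
$$\tau_\ell=\frac{\epsilon^{2/p}}{(16D)^2d_{\ell-1}}\qquad(1\le\ell\le L+1).$$
Choose $d_\ell$ recursively so that Lemma 5, at level $\ell$ and time $\tau_\ell$, gives
$$\|y_J-\tilde y_J\|_*\le c'/2.\tag{13}$$
Again write $Y^\ell=Y_q^{\tau_\ell}$.

### Step 1. Choosing a level

Put
$$[\![V]\!]^p=\mathbb I\,\frac1N\sum_{i=1}^N\big|\sqrt N\,V_{\{i\}}\big|^p .$$
By Lemma 4(2), $[\![Y^\ell]\!]\le2D$. The parallelogram law and $p\ge2$ give
$$|a|^p+|b|^p\ge2\big|\tfrac{a+b}2\big|^p+2\big|\tfrac{b-a}2\big|^p .$$
For a random vector $b$ with mean $a$, Jensen's inequality then gives $\mathbb E|b|^p-|a|^p\ge2^{1-p}\mathbb E|b-a|^p$. Applying this to the martingale $(Y^\ell)$, we obtain
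$$\sum_{\ell=1}^L[\![Y^{\ell+1}-Y^\ell]\!]^p\le(4D)^p.$$
Fix $\ell$ with $[\![Y^{\ell+1}-Y^\ell]\!]\le\epsilon^{1/p}/4$. Use the notation of Section 4 at this level, with $\tau=\tau_\ell$.

The quantity $(d/h)|V_H|^2$ is the average of $N|V_{\{i\}}|^2$ over $i\in\bigcup H$. Since $H$ is uniform, Jensen's inequality gives
$$\big\|\sqrt{d/h}\,Y^\ell_H\big\|_*\le2D,\qquad\big\|\sqrt{d/h}\,(Y^{\ell+1}-Y^\ell)_H\big\|_*\le\epsilon^{1/p}/4.\tag{14}$$

### Step 2. Sparse resampling

Let $\Lambda\subseteq\Gamma$ contain each label independently with probability $\epsilon$, and put $V_{H,\Lambda}=\sum_{b\in\Lambda}V_{H,b}$. Obtain $B'$ from $B$ by resampling the coordinates of $(H,\Lambda)$.

By (C), $x_q(B_1-B_1')(\sigma)$ is a Gaussian of variance $2h/d$ if $b(\sigma)\in\Lambda$, and is zero otherwise. So (4) gives
$$\|f_q(B_1)-f_q(B'_1)\|_*\ge\gamma_p\epsilon^{1/p}\sqrt{2h/d}-o(1).$$
Replace both terms by their smoothed versions at time $\tau_{\ell+1}$. By Lemma 4(3) this costs at most
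$$4\gamma_pD\sqrt{\tau_{\ell+1}}=\frac{\gamma_p\epsilon^{1/p}}{4\sqrt d}.$$
The difference of the smoothed terms therefore has norm at least $\gamma_p\epsilon^{1/p}\sqrt{h/d}$. By (7),
$$\big\|\sqrt{d/h}\,Y^{\ell+1}_{H,\Lambda}\big\|_*\ge\tfrac2\pi\epsilon^{1/p}\ge\tfrac12\epsilon^{1/p}.$$

Put $R(b)=(d/h)|Y^\ell_{H,b}|^2=h^{-1}\sum_{J\in H}|y_{J,b}|^2$. The last bound and (14) give
$$\mathbb I\Big(\sum_{b\in\Lambda}R(b)\Big)^{p/2}\ge4^{-p}\epsilon,\qquad\mathbb I\Big(\sum_bR(b)\Big)^{p/2}\le(2D)^p.$$
The set $\Lambda$ is independent of $R$. Applying (12) to $Z_b=1_{b\in\Lambda}R(b)$, and using the choice of $\epsilon$, we get
$$\mathbb I\sum_bR(b)^{p/2}\ge c.\tag{15}$$

### Step 3. Different blocks use the same labels

Define the overlap
$$O(y_J,y_{J'})=\Big(\sum_b\min(|y_{J,b}|,|y_{J',b}|)^p\Big)^{1/p}.$$
It is 1-Lipschitz in each argument. Separating the largest term of $R(b)$ from the others,
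$$R(b)\le h^{-1}\max_J|y_{J,b}|^2+\max_{J\ne J'}\min(|y_{J,b}|,|y_{J',b}|)^2 .$$
Since $\sum_b|y_{J,b}|^p\le|y_J|^p$, inequality (15) implies
$$c\le2^{p/2}\Big(h^{1-p/2}(2D)^p+h^2\|O(y_J,y_{J'})\|_*^p\Big).$$
Thus $\|O(y_J,y_{J'})\|_*\ge2c'$. By (13), $\|O(\tilde y_J,\tilde y_{J'})\|_*\ge c'$.

Let
$$s=\max_b\min(|\tilde y_{J,b}|,|\tilde y_{J',b}|),\qquad G=\max(|\tilde y_J|,|\tilde y_{J'}|),\qquad\vartheta=\frac{p-2}{p+4}.$$
When $G>0$ we have $\Psi\ge s^{p+4}/G^4$. Therefore, in all cases,
$$O(\tilde y_J,\tilde y_{J'})^p\le s^{p-2}G^2\le\Psi^{\vartheta}G^{p(1-\vartheta)}.$$
Now $\mathbb I\,G^p\le2(2D)^p$, so Hölder's inequality and Lemma 6 give
$$(c')^p\le2(2D)^p\operatorname{val}^{\vartheta}.$$
This bounds $\operatorname{val}$ below by a positive constant depending only on $p$ and $D$. The scheme also depends only on $p$ and $D$. This completes the proof of Proposition 3, and hence of Theorem 1. ∎
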